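\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,bm,enumitem}
\usepackage[all]{xy}
\usepackage[margin=1.05in]{geometry}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator*{\colim}{colim}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\iMap}{\underline{\Map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bpi}{\bm{\pi}}
\newcommand{\K}{\mathbf K}
\newcommand{\LG}{\mathscr G}
\newcommand{\Fl}{\mathscr F}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Lmot}{\mathrm L_{mot}}
\newcommand{\hq}{/\!\!/}
\setlist[enumerate]{noitemsep,topsep=2pt}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
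\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\title{\bf On weight shifting and the motivic homotopy of split groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a split, simply connected, almost simple group $G$ over an arbitrary field, we identify the $\Gm$-loop space of $BG$ with a finite colimit of homogeneous spaces indexed by the faces of an alcove. This extends the exotic equivalence $S^{3,1}\simeq\Omega^{1,1}\mathrm{HP}^\infty$ of Asok, Bachmann and Hopkins to all types and all characteristics. As an application, we show that $BE_8\to K(\Z(2),4)$ has $7$-connected fibers. In particular, $CH^2$ classifies Nisnevich locally trivial $E_8$-torsors on smooth affine varieties of dimension at most $7$.
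\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}
In classical topology, a compact Lie group $K$ is the loop space of its classifying space. When $K$ is simple and simply connected, it also has a description in terms of roots: its conjugacy classes are parameterized by a simplex, the alcove, so $K$ is glued from finitely many homogeneous spaces. Bott and Samelson used the related geometry of $\Omega K$ to compute homotopy groups of the exceptional groups. They found that $\pi_3$ is the only non-zero homotopy group of $E_8$ below degree $15$ \cite{BS58}.

In this work, we establish motivic versions of these results. There are two circles in motivic homotopy theory. The simplicial loop space of $BG$ is $G$ for the groups considered here, but there is no formal description of the $\Gm$-loop space $\Omega^{1,1}BG$. Asok, Bachmann and Hopkins discovered that in characteristic $0$ there is an equivalence
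\[
\Omega^{1,1}BSL_2\simeq S^{3,1}
\]
\cite[Theorem 2]{ABH25}. Since $SL_2\simeq S^{3,2}$, the group reappears with its weight lowered by one. Their proof compares the James filtration with the Schubert filtration of the affine Grassmannian and then applies their Whitehead theorem. The comparison is special to $SL_2$, and it handles Schubert varieties by resolution of singularities \cite[Remark 6.3]{ABH25}.

We show that this weight shifting occurs for every split simply connected group. Assume $k$ is a field and $G$ is a split, simply connected, almost simple $k$-group with split maximal torus $T$. Write $S$ for the set of nodes of the extended Dynkin diagram. For $I\subsetneq S$, let $G_I\subset G$ be the reductive subgroup containing $T$ whose simple roots are indexed by $I$. Classifying spaces and quotients are formed in the Nisnevich topology.

\begin{thmintro}[See Theorem~\ref{thm:main}]\label{intro:main}
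Over any field $k$, there are equivalences of motivic spaces
\[
\Omega^{1,1}BG\simeq\colim_{I\subsetneq S}G/G_I
\qquad\text{and}\qquad
\iMap(\Gm,BG)\simeq\colim_{I\subsetneq S}BG_I .
\]
\end{thmintro}

Over $\mathbb C$, the first colimit realizes to the compact form of $G$, decomposed into conjugacy classes. For $SL_2$ it is the suspension of $SL_2/T\simeq\PP^1$, so the exotic equivalence holds in every characteristic. For $SL_n$ and $Sp_{2n}$ it is a finite colimit of smooth varieties, so $\Omega^{1,1}BG$ is compact.

The proof yields an unstable cell structure on $\Omega^{1,1}G$, which we use to study $BG$ itself. Suppose $G$ is not of symplectic type, i.e., not of type $A_1$ or $C_r$. Then the motivic cohomology group $H^{4,2}(BG,\Z)$ is infinite cyclic, and we write $c$ for a generator. Define $d(G)$ by the following table.
\[
\begin{array}{c|ccccc}
\text{type}& A_r\ (r\ge2),\ G_2 & B_r\ (r\ge3),\ D_r\ (r\ge4),\ F_4 & E_6&E_7&E_8\\ \hline
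d(G)&2&3&4&5&7
\end{array}
\]

\begin{thmintro}[See Theorems~\ref{thm:connectivity} and~\ref{thm:next}]\label{intro:conn}
The map $c:BG\to K(\Z(2),4)$ has $d(G)$-connected fibers. In types $E_7$ and $E_8$, the first non-vanishing homotopy sheaf of $\fib(c)$ is $\bpi_6\cong\K^{MW}_6$ and $\bpi_8\cong\K^{MW}_8$, respectively.
\end{thmintro}

This has two concrete consequences. The first classifies torsors, and the second continues Matsumoto's description of $K_2$ into higher degrees.

\begin{thmintro}[See Corollaries~\ref{cor:torsors} and~\ref{cor:fields}]
Assume $G$ is not of symplectic type.
\begin{enumerate}
\item If $X$ is a smooth affine $k$-scheme, then $c:H^1_{\mathrm{Nis}}(X,G)\to CH^2(X)$ is bijective for $\dim X\le d(G)$ and surjective for $\dim X=d(G)+1$.
\item For $i<d(G)$, there are isomorphisms $\pi_i\,G(k[\Delta^\bullet])\cong H^{3-i}(k,\Z(2))$. In particular, $\pi_2\,G(k[\Delta^\bullet])\cong K_3^{ind}(k)$ if $d(G)\geq3$.
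\end{enumerate}
\end{thmintro}

Theorem~\ref{intro:main} rests on the motivic contractibility of the affine building (Theorem~\ref{thm:building}). The topological statement goes back to Quillen and Garland--Raghunathan; see \cite{Mit88}. The resulting decomposition of classifying spaces is due to Kitchloo; see \cite{BK02}. The topological arguments use closed Schubert varieties. We use instead the open cover of an affine flag variety by translates of the big cell. Zariski descent then supplies the homotopy pushouts, and singularities play no role. The same cover gives Theorem~\ref{intro:conn} after applying $\Omega^{1,1}$. This functor loses only birational sheaves, and a separate argument shows that the fiber of $c$ cannot begin with such a sheaf.

\subsubsection*{Notation, conventions and relation to other work}
We use the notation of \cite{ABH25} for motivic spaces and connectivity. A presheaf on $\mathrm{Sm}_k$ is regarded as a motivic space by applying $\Lmot$, and \emph{equivalence} means motivic equivalence. Homotopy sheaves $\bpi_i$, loop spaces and internal mapping spaces are formed after applying $\Lmot$. We write $X\hq H$ for homotopy orbits. As $\Lmot$ preserves colimits and finite products, the bar construction gives the following principle.
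\begin{itemize}
\item[$(\ast)$] If a homomorphism $H'\to H$ and an equivariant map $X'\to X$ are both equivalences, then so is $X'\hq H'\to X\hq H$.
\end{itemize}

The spaces in Theorems~\ref{intro:main} and~\ref{intro:conn} are defined over the prime field, and their formation commutes with essentially smooth base change \cite[Appendix A]{Hoy15}. We therefore assume that $k$ is perfect when proving these theorems. We use Morel's basic results \cite{Mor12} freely. In particular, $\A^n\smallsetminus0$ is $(n-2)$-connected, and Postnikov truncations of connected motivic spaces are motivic spaces. If $X$ is pointed and connected, then $\Omega^{1,1}X$ is connected and $\bpi_i(\Omega^{1,1}X)\cong\bpi_i(X)_{-1}$, where the contraction $(-)_{-1}$ is exact \cite[3.1.18--3.1.19]{AFH22}.

The identification of $\Omega^{1,1}G$ with the affine Grassmannian is due to Bachmann \cite{Bac19}. Bachmann and Hopkins have computed the homology of $\Omega^{1,1}SL_n$ in positive characteristic \cite{BH26}. Motivic cell structures on finite-dimensional flag varieties are studied in \cite{Wen10,MS23}. For $SL_n$, $G_2$ and the spin groups, low-degree homotopy sheaves and torsors were studied by other methods; see \cite{Mor12,AHW19,Wen18}. The new cases of Theorem~\ref{intro:conn} are thus, to our knowledge, $F_4$, $E_6$, $E_7$ and $E_8$. We do not treat non-split groups or \'etale classifying spaces.

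\section{Loop groups and parahoric subgroups}
For a $k$-algebra $R$, set $\LG(R)=G(R[t,t^{-1}])$. Write $\LG_*\subset\LG$ for the kernel of evaluation at $t=1$.

\subsubsection*{Loop groups as loop spaces}
We use affine representability for $G$ \cite{AHW18,AHW20} in the following form. If $U$ is smooth and affine, then $\Sing G(U)\to\Lmot G(U)$ is a homotopy equivalence, and $H^1_{\mathrm{Nis}}(U,G)\cong[U,BG]$. Since $G$ is $\A^1$-connected, we also have $G\simeq\Omega BG$ \cite[Theorem 2.4.1]{AWW17}. The next result is essentially contained in \cite{Bac19}.

\begin{proposition}\label{prop:loops}
There are equivalences $\LG_*\simeq\Omega^{1,1}G$, $B\LG_*\simeq\Omega^{1,1}BG$ and $B\LG\simeq\iMap(\Gm,BG)$.
\end{proposition}

\begin{proof}
For $U$ smooth and affine, $\Sing\LG(U)=\Sing G(U\times\Gm)\simeq\Lmot G(U\times\Gm)$. Thus the homomorphism $\LG\to\iMap(\Gm,G)$ is an equivalence, and so is its retract $\LG_*\to\Omega^{1,1}G$. The spaces $\Omega^{1,1}BG$ and $\iMap(\Gm,BG)$ are connected. They are therefore the classifying spaces of their loop groups $\Omega^{1,1}G$ and $\iMap(\Gm,G)$, and we conclude by $(\ast)$.
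\end{proof}

\subsubsection*{Parahoric subgroups}
The affine roots are the functions $a=\alpha+j$ on $X_*(T)\otimes\mathbb R$, where $\alpha$ is a root and $j\in\Z$. The root group $U_a\subset\LG$ consists of the elements $x_\alpha(bt^j)$ with $b\in R$. Write $S=\{0,\dots,r\}$, and let $a_i$ be the simple affine roots, so that $1-a_0$ is the highest root. The reflections $s_i$ generate the affine Weyl group $W$, whose length function is denoted by $\ell$. Since $G$ is simply connected, $W$ is the semi-direct product of $X_*(T)$ and the finite Weyl group. We represent its elements in $N_G(T)(k[t^{\pm1}])$.

\begin{construction}\label{con:parahoric}
Suppose $x=\lambda/n$ with $\lambda\in X_*(T)$ and $n\geq 1$. Define
\[
\iota_x:\LG(R)\longrightarrow G(R[u^{\pm1}]),\qquad \iota_x(g)=\lambda(u)\,g(u^n)\,\lambda(u)^{-1}.
\]
This homomorphism is injective. Its image is the fixed point functor for the action of the group scheme $\mu_n$ given by $h(u)\mapsto\lambda(\zeta)^{-1}h(\zeta u)\lambda(\zeta)$. Set
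\[
P_x(R)=\iota_x^{-1}G(R[u]),\qquad L_x(R)=\iota_x^{-1}G(R).
\]
Let $U_x^+(R)$ and $U_x^-(R)$ be the preimages of the kernels of $G(R[u])\to G(R)$ and $G(R[u^{-1}])\to G(R)$, where the variable is sent to $0$. These are closed subgroup functors of $\LG$, and $P_x=U_x^+\rtimes L_x$. They are preserved by $T$-conjugation and by rescaling $t$. Conjugation by $w\in W$ carries the groups attached to $x$ to those attached to $wx$.

Substituting $su^{-1}$ for $u^{-1}$ defines endomorphisms $\phi^x_s$ of $U_x^-\rtimes L_x$, parameterized by $s\in\A^1$. Here $\phi^x_1$ is the identity and $\phi^x_0$ is the projection to $L_x$. For invertible $s$ we have
\begin{equation}\label{eq:phi}
\phi^x_s(g)=\lambda(s)^{-1}g(s^{-n}t)\lambda(s).
\end{equation}
This formula defines an automorphism of $\LG$ preserving the groups attached to every rational point. Since $\Gm$ is schematically dense in $\A^1$, the homotopy $\phi^x$ preserves the intersection of $U_x^-\rtimes L_x$ with any of these groups. In particular, $U_x^-$ and $U_x^-\cap U_{x'}^-$ are contractible. Likewise $U_x^+$ is contractible, so $L_x\to P_x$ is an equivalence.
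\end{construction}

The following facts are standard; compare \cite{dCHL18}. We derive them from the case $x=0$ of the last one \cite{Fal03}: the multiplication map
\[
\ker\big(G(R[u^{-1}])\to G(R)\big)\times G(R[[u]])\longrightarrow G(R((u)))
\]
is an open immersion of functors of $R$.

\begin{lem}\label{lem:parahoric}
Suppose $x,x',y$ are rational points and $x$ lies in the closure of the facet containing $y$.
\begin{enumerate}
\item Evaluation at $t=1$ identifies $L_x$ with the split reductive subgroup of $G$ containing $T$ whose roots are the $\alpha$ with $\alpha(x)\in\Z$.
\item The group $L_x\cap P_{x'}$ is the parabolic subgroup of $L_x$ whose root groups are the $U_a$ with $a(x)=0\le a(x')$. The unipotent radical of the opposite parabolic is $L_x\cap U_{x'}^-$.
\item The groups $P_x$, $L_x$ and $U_x^\pm$ depend only on the facet of $x$. Moreover, $L_y\subset L_x$, $P_y\subset P_x$ and $U_y^-=U_x^-\rtimes(L_x\cap U_y^-)$.
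\item Multiplication $U_x^-\times P_x\to\LG$ is an open immersion of functors.
\end{enumerate}
\end{lem}

\begin{proof}
The map $\iota_x$ identifies $L_x$ with the centralizer $H$ of $\lambda(\mu_n)$, and it agrees on $L_x$ with evaluation at $1$. The group $H$ is smooth, and $H^\circ$ is reductive with the stated roots \cite[\S A.8]{CGP15}. The group $H/H^\circ$ is the stabilizer of $x$ in $W$ modulo the subgroup generated by reflections fixing $x$. This quotient is trivial because $W$ is an affine reflection group, which proves (1).

For (2), choose a common denominator $n$ for $x$ and $x'$. On $H$, the map $\iota_{x'}\iota_x^{-1}$ is conjugation by $\nu(u)$, where $\nu=n(x'-x)$. The two groups in question are therefore the parabolic and the opposite unipotent subgroup attached to $\nu$.

For (3), note that $L_x$ is generated by $T$ and the $U_a$ with $a(x)=0$. This gives the assertions about $L_x$. If $g\in U_x^+(R)$, then $\iota_x(g)$ lies in the big cell of $G$ over $R[[u]]$, so $g$ lies in the big cell over $R((t))$. Thus $U_x^+(R)$ consists of the $g\in\LG(R)$ in this cell such that
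\begin{itemize}[noitemsep,topsep=2pt]
\item the $T$-coordinate lies in $\ker(T(R[[t]])\to T(R))$, and
\item the $\alpha$-coordinate involves only powers $t^j$ with $\alpha(x)+j>0$.
\end{itemize}
This description depends only on the facet, and it shows that $U_x^+\subset U_y^+\subset P_x$. Symmetrically, $U_x^-\subset U_y^-\subset U_x^-L_x$. Statement (3) follows.

Finally, the locus where $\iota_x(g)$ factors as $h_-h_+$ in the big cell of the loop group is open. On it, $h_+=h_-^{-1}\iota_x(g)$ lies in $G(R[u])$. Both factors are fixed by $\mu_n$ because the factorization is unique, and this proves (4).
\end{proof}

\begin{lem}\label{lem:gallery}
Suppose $y$ and $y'$ are rational points of open alcoves separated by $m$ walls. Then the affine roots with $a(y')<0<a(y)$ can be ordered as $b_1,\dots,b_m$ so that multiplication
\[
(U_{y'}^-\cap U_y^-)\times U_{b_m}\times\dots\times U_{b_1}\longrightarrow U_{y'}^-
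\]
is an isomorphism of functors.
\end{lem}

\begin{proof}
Choose a minimal gallery, with points $y'=y_0,\dots,y_m=y$ in its alcoves. Choose $z_j$ in the panel between $y_{j-1}$ and $y_j$, and let $b_j$ be the affine root vanishing at $z_j$ and negative at $y_{j-1}$. Then $b_j(y_i)<0$ exactly when $i<j$. Lemma~\ref{lem:parahoric} gives
\[
U^-_{y_{j-1}}=U^-_{z_j}\rtimes U_{b_j}\subset U^-_{y_j}U_{b_j}.
\]
By iteration, each $g\in U_{y'}^-(R)$ can be written $g_-v_m\cdots v_1$ with $g_-\in U_y^-(R)$ and $v_j\in U_{b_j}(R)$. The $v_j$ lie in $U_{y'}^-\cap U_y^+$, so $g_-$ also lies in $U_{y'}^-$.

Since $U_y^-\cap U_y^+$ is trivial, $g$ determines the product $v_m\cdots v_1$. Since $v_m\cdots v_2$ lies in $U_{z_1}^-$, this product determines $v_1$, and inductively all the $v_j$.
\end{proof}

\subsubsection*{The Birkhoff decomposition}
For $I\subsetneq S$, consider the facet where $a_i=0$ for $i\in I$ and $a_i>0$ for $i\notin I$. We write $P_I$, $L_I$ and $U_I^\pm$ for the associated groups, and $G_I\cong L_I$ for the image of $L_I$ in $G$. The finite group $W_I=\langle s_i:i\in I\rangle$ has representatives in $L_I(k)$. Hence the translate $wV_I$ of the open subfunctor
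\[
V_I:=U_I^-P_I=U_\emptyset^-P_I\subset\LG
\]
depends only on the coset $wW_I$.

Suppose $F/k$ is a field, and set $B^\pm=U_\emptyset^\pm(F)T(F)$. These groups are part of a twin BN-pair in $\LG(F)$ with Weyl group $W$ \cite[Chapter I]{Abr96}. We need the following consequences \cite[\S6.3]{AB08}, in which $C(w):=B^-wB^+$:
\begin{equation}\label{eq:twin}
\LG(F)=\coprod_{w\in W}C(w),\qquad s_iC(w)\subset C(w)\cup C(s_iw),\qquad C(w)s_i\subset C(w)\cup C(ws_i).
\end{equation}
Set $Z_w=U_\emptyset^-\cap wU_\emptyset^-w^{-1}$. Lemma~\ref{lem:gallery} shows that $U_\emptyset^-\subset Z_w\cdot wU_\emptyset^+w^{-1}$. Together with \eqref{eq:twin} and the subword description of the Bruhat order, this gives
\begin{equation}\label{eq:cells}
C(w)=Z_w(F)\,wB^+\subset wV_\emptyset(F)\subset\bigcup_{v\le w}C(v).
\end{equation}

Call $\Theta\subset W$ \emph{closed} if it is non-empty and downward closed in the Bruhat order. In that case, write $V_I^\Theta$ for the union of the open subfunctors $wV_I$ with $w\in\Theta$. We have $V_I(F)=V_\emptyset(F)P_I(F)$ and $P_I(F)=B^+W_IB^+$. Therefore \eqref{eq:twin} and \eqref{eq:cells} imply
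\begin{equation}\label{eq:opens}
V_I^\Theta(F)=\bigcup_{v\in\Theta W_I}C(v).
\end{equation}
An open subfunctor is determined by its points over fields. In particular, $V_I^W=\LG$.

\section{Cell structures and the affine building}
Write $\Fl_I=\LG/P_I$ and $\Fl_I^\Theta=V_I^\Theta/P_I$ for the quotient Nisnevich sheaves on $\mathrm{Sm}_k$. Starting from a finite closed subset, we can exhaust $W$ by closed subsets by repeatedly adjoining a shortest element of the complement. We first analyze a single step.

\subsubsection*{Attaching cells}
\begin{proposition}\label{prop:attach}
Suppose $\Theta$ and $\Theta'=\Theta\sqcup\{w\}$ are closed, and set $D=\{i\in S: ws_i<w\}$. There are pushout squares of motivic spaces, natural in $I\subsetneq S$,
\[
\xymatrix{A_I\ar[r]\ar[d]&O_I\ar[d]\\ \Fl_I^\Theta\ar[r]&\Fl_I^{\Theta'},}
\]
in which $O_I$ is contractible and the following statements hold.
\begin{enumerate}
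\item If $I\cap D\ne\emptyset$, then $A_I=O_I$.
\item If $I\cap D=\emptyset$, then $A_\emptyset\to A_I$ is an equivalence.
\item There is an equivalence $A_\emptyset\simeq\A^{\ell(w)}\smallsetminus0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $O_I=wV_I/P_I\cong U_I^-$ and $A_I=O_I\cap\Fl_I^\Theta$. The square presents a sheaf as the union of two subsheaves, so it is a homotopy pushout. If $i\in I\cap D$, then $wV_I=ws_iV_I$ and $ws_i\in\Theta$. This proves (1).

Suppose $I\cap D=\emptyset$. Then $w$ is the least element of $wW_I$ in the Bruhat order, so $w\notin\Theta W_I$. Every $v<w$ lies in $\Theta$. By \eqref{eq:cells} and \eqref{eq:opens}, for every field $F/k$ we obtain
\begin{equation}\label{eq:complement}
(wV_\emptyset\cap V_I^\Theta)(F)=wV_\emptyset(F)\smallsetminus C(w).
\end{equation}
The right side does not involve $I$. Thus $A_\emptyset$ is the preimage of $A_I$ under $O_\emptyset\to O_I$. By Lemma~\ref{lem:parahoric}, this map is the projection $U_I^-\times(L_I\cap U_\emptyset^-)\to U_I^-$, and $L_I\cap U_\emptyset^-$ is an affine space. This proves (2).

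For (3), identify $wU_\emptyset^-w^{-1}$ with $O_\emptyset$ by $g\mapsto gwP_\emptyset$. Lemma~\ref{lem:gallery} gives $O_\emptyset\cong Z_w\times\A^{\ell(w)}$. By \eqref{eq:cells}, the points coming from $C(w)$ are exactly those of $Z_w\times\{0\}$. Hence \eqref{eq:complement} identifies $A_\emptyset$ with $Z_w\times(\A^{\ell(w)}\smallsetminus0)$, and $Z_w$ is contractible by Construction~\ref{con:parahoric}.
\end{proof}

Thus $\Fl_I$ has one cell for each element $w$ of the set $W^I$ of minimal representatives of $W/W_I$. The cell is attached along $\A^{\ell(w)}\smallsetminus0$.

\begin{cor}\label{cor:truncated}
Suppose $\Theta$ is finite and closed, and every element of $W^I\smallsetminus\Theta$ has length at least $m$. If $Y$ is an $n$-truncated motivic space, then $\Map(\Fl_I,Y)\to\Map(\Fl_I^\Theta,Y)$ is an equivalence for $n\le m-2$ and an inclusion of components for $n=m-1$.
\end{cor}

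\begin{proof}
Since $\A^j\smallsetminus0$ is $(j-2)$-connected, the map $\Map(\ast,Y)\to\Map(\A^j\smallsetminus0,Y)$ is $(n-j)$-truncated. By Proposition~\ref{prop:attach}, the map in the statement is the limit of a tower of pullbacks of such maps with $j\ge m$.
\end{proof}

\begin{lem}\label{lem:levi}
For $I,J\subsetneq S$, the inclusion of the flag variety $L_J/(L_J\cap P_I)$ in $\Fl_I^{W_J}$ is an equivalence.
\end{lem}

\begin{proof}
The flag variety is a Zariski quotient of $L_J$, so it is a subsheaf of $\Fl_I$. It lies in $\Fl_I^{W_J}$ by \eqref{eq:opens} and the Bruhat decomposition of $L_J$.

Choose $x$ in the facet indexed by $J$. Since $U_I^-\subset U_\emptyset^-\subset U_J^-L_J$, the homotopy $\phi^x$ is defined on $U_I^-$ and preserves it. For $w\in W_J$, represented in $L_J(k)$, define a homotopy on $wV_I/P_I$ by
\[
wgP_I\longmapsto w\phi^x_s(g)P_I\qquad(g\in U_I^-).
\]
For invertible $s$ this is induced by the automorphism \eqref{eq:phi}, which fixes $L_J$ pointwise. The homotopies therefore agree on overlaps over $\Gm$, hence over $\A^1$, because $P_I$ is closed. They glue to an $\A^1$-deformation retraction onto $L_J/(L_J\cap P_I)$.
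\end{proof}

\subsubsection*{Contractibility of the building}
\begin{theorem}\label{thm:building}
The motivic space $\colim_{I\subsetneq S}\LG/P_I$ is contractible.
\end{theorem}

\begin{proof}
Set $\mathscr B^\Theta=\colim_{I\subsetneq S}\Fl_I^\Theta$. The indexing poset has an initial object, so any diagram of contractible spaces on it has contractible colimit. In particular, $\mathscr B^{\{1\}}$ is contractible. It suffices to show that $\mathscr B^\Theta\to\mathscr B^{\Theta'}$ is an equivalence in the situation of Proposition~\ref{prop:attach}. This map is a cobase change of $\colim_IA_I\to\colim_IO_I\simeq\ast$, so it is enough to show that $\colim_IA_I$ is contractible.

The set $D$ is non-empty because $w\neq1$, and $D\neq S$ because the Coxeter group $W$ is infinite. Choose $e\in S\smallsetminus D$. We claim that $A_{I\smallsetminus\{e\}}\to A_I$ is an equivalence for every $I\subsetneq S$. If $I$ meets $D$, both spaces are contractible by Proposition~\ref{prop:attach}(1). Otherwise both receive an equivalence from $A_\emptyset$, by Proposition~\ref{prop:attach}(2).

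It follows that $I\mapsto A_I$ is left Kan extended from the poset of subsets of $S\smallsetminus\{e\}$. Its colimit is therefore $A_{S\smallsetminus\{e\}}$, which is contractible since $S\smallsetminus\{e\}$ meets $D$.
\end{proof}

\section{Weight shifting for classifying spaces}
We can now compute the based and free $\Gm$-loop spaces of $BG$.

\begin{theorem}\label{thm:main}
Assume $k$ is a field and $G$ is a split, simply connected, almost simple $k$-group. There are equivalences
\[
\colim_{I\subsetneq S}G/G_I\simeq\Omega^{1,1}BG
\qquad\text{and}\qquad
\colim_{I\subsetneq S}BG_I\simeq\iMap(\Gm,BG).
\]
\end{theorem}

\begin{proof}
Form $\mathscr E=\colim_I\LG/L_I$ in Nisnevich sheaves of spaces, with its left action of $\LG$. The maps $\LG/L_I\to\LG/P_I$ are equivalences by $(\ast)$, so $\mathscr E$ is contractible by Theorem~\ref{thm:building}. Another application of $(\ast)$ gives $\mathscr E\hq\LG_*\simeq B\LG_*$ and $\mathscr E\hq\LG\simeq B\LG$.

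Homotopy orbits commute with colimits. Evaluation at $1$ identifies $\LG_*\backslash\LG$ with $G$, and it identifies the diagram $I\mapsto L_I$ with $I\mapsto G_I$. Thus
\[
\mathscr E\hq\LG_*\simeq\colim_IG/G_I
\qquad\text{and}\qquad
\mathscr E\hq\LG\simeq\colim_IBG_I.
\]
We conclude by Proposition~\ref{prop:loops}.
\end{proof}

\begin{cor}
Over any field, the map $S^{3,1}\to\Omega^{1,1}\mathrm{HP}^\infty$ adjoint to the inclusion of the bottom cell is an equivalence.
\end{cor}

\begin{proof}
For $G=SL_2$ we have $G_\emptyset=T$ and $G_{\{0\}}=G_{\{1\}}=G$. Theorem~\ref{thm:main} identifies the target with the pushout of $\ast\leftarrow SL_2/T\to\ast$, which is $S^{3,1}$. The bottom cell $S^{4,2}\to\mathrm{HP}^\infty\simeq BSL_2$ induces an isomorphism on $\bpi_2$. Its adjoint therefore induces on $\bpi_2$ the canonical isomorphism $\K_1^{MW}\to(\K_2^{MW})_{-1}$. By Morel's degree theorem, $\bpi_2$ identifies $[S^{3,1},S^{3,1}]$ with the endomorphisms of $\K^{MW}_1$, so the adjoint is invertible.
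\end{proof}

\begin{rem}
If $G$ is $SL_n$ or $Sp_{2n}$, then every $G_I$ is special. The sheaves $G/G_I$ are then smooth varieties, and $\Omega^{1,1}BG$ is compact. In other types, $G/G_I$ may be a proper subsheaf of the quotient variety, and we make no compactness claim. For $k=\mathbb C$, the realization of $G/G_I$ is the conjugacy class of $\exp(x)$ in the compact form $K$, for $x$ in the facet indexed by $I$. These classes glue over the alcove to give $K$.
\end{rem}

\section{Birational sheaves and connectivity}
To pass from $\Omega^{1,1}BG$ back to $BG$, we must control the sheaves killed by contraction. The idea of doing so by a condition on weights comes from the theory of weak cellularity in \cite{ABH23}. We need only a simple instance, which we prove directly.

\begin{defn}
A strictly $\A^1$-invariant sheaf $\mathbf N$ is \emph{birational} if $\mathbf N_{-1}=0$. A pointed motivic space $X$ has \emph{positive weight} if $\tilde H^*(X,\mathbf N)=0$ for every birational $\mathbf N$.
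\end{defn}

If $\mathbf N$ is birational and $V$ is a dense open subscheme of a smooth scheme $U$, then
\begin{equation}\label{eq:birational}
H^*(U,\mathbf N)\cong H^*(V,\mathbf N).
\end{equation}
Indeed, stratify $U\smallsetminus V$ by smooth schemes $Z$ with trivial normal bundles. By homotopy purity, $U/V$ is then an iterated extension of spaces $S^{2j,j}\wedge Z_+$ with $j\ge1$, while $\Omega^{1,1}K(\mathbf N,n)$ is contractible.

\begin{lem}\label{lem:positive}
The spaces $BG$ and $K(\Z(2),4)$ have positive weight.
\end{lem}

\begin{proof}
Spaces of positive weight are closed under pointed colimits. Each $G^m$ is a rational variety, so it has positive weight by \eqref{eq:birational}. Hence so does $BG$.

Set $M=\Z_{tr}(\Gm^{\wedge2})$. By the definition of $\Z(2)$ and Voevodsky's homotopy invariance theorem \cite{MVW06}, $K(\Z(2),4)$ is equivalent to the double bar construction on $M$. It thus suffices to treat the presheaves of pointed sets $M^m$. We use Suslin's rational contraction \cite{Sus03}.

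For a presheaf of spaces $Y$, set $(RY)(U)=\colim_VY(V)$, where $V$ runs over the open neighborhoods of $U\times\{0,1\}$ in $U\times\A^1$. The evaluations $e_0,e_1:RY\to Y$ are both left inverse to the pullback map $Y\to RY$. For $Y=K(\mathbf N,n)$ with $\mathbf N$ birational, this pullback is a sectionwise equivalence by \eqref{eq:birational} and homotopy invariance. In that case $e_0\simeq e_1$.

Now compose a finite correspondence from $U$ to $\Gm^2$ with the homotopy
\[
(x_1,x_2)\longmapsto(\tau x_1+1-\tau,\ \tau x_2+1-\tau).
\]
The result is a finite correspondence from $U\times\A^1$ to $\A^2$. Since its support is finite over $U\times\A^1$, it takes values in $\Gm^2$ over a neighborhood of $U\times\{0,1\}$. The homotopy preserves the subschemes $x_i=1$. We obtain a map $\sigma:M^m\to R(M^m)$ with $e_1\sigma=\mathrm{id}$ and $e_0\sigma=0$. For any $f:M^m\to K(\mathbf N,n)$, it follows that
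\[
f\simeq e_1\circ Rf\circ\sigma\simeq e_0\circ Rf\circ\sigma\simeq f\circ0 .
\]
Every cohomology class on $M^m$ is therefore pulled back from the point.
\end{proof}

\begin{lem}\label{lem:detect}
Suppose $f$ is a map of pointed $1$-connected spaces of positive weight, with $(n-1)$-connected fibers for some $n\ge2$. Set $\mathbf A=\bpi_n(\fib(f))$.
\begin{enumerate}
\item If $\mathbf A_{-1}=0$, then $\mathbf A=0$.
\item If $\mathbf A_{-1}\cong\K^{MW}_j$ for some $j\ge1$, then $\mathbf A\cong\K^{MW}_{j+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
The space $C=\cof(f)$ has positive weight. By the relative Hurewicz theorem \cite[Theorem 3.6]{ABH25}, it is $n$-connected and $\bpi_{n+1}(C)\cong\mathbf A$. Hence $\Hom(\mathbf A,\mathbf N)\cong H^{n+1}(C,\mathbf N)=0$ for every birational $\mathbf N$. Taking $\mathbf N=\mathbf A$ proves (1).

Moreover, every extension $0\to\mathbf N\to\mathbf A'\to\mathbf A\to0$ with $\mathbf N$ birational splits. Indeed, $H^{n+2}(C,\mathbf N)=0$, so the fundamental class $C\to K(\mathbf A,n+1)$ lifts to $K(\mathbf A',n+1)$. Applying $\bpi_{n+1}$ to a lift gives a splitting.

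For (2), recall that $\K^{MW}_j$ is the free strictly $\A^1$-invariant sheaf on $\Gm^{\wedge j}$. The given isomorphism thus corresponds to a pointed map $\Gm^{\wedge j+1}\to\mathbf A$. This extends to a map $\psi:\K_{j+1}^{MW}\to\mathbf A$ whose contraction is an isomorphism. The cokernel of $\psi$ is a birational quotient of $\mathbf A$, so it vanishes. The kernel $\mathbf N$ is birational, so it is a direct summand of $\K^{MW}_{j+1}$. As $\Hom(\K_{j+1}^{MW},\mathbf N)=\mathbf N_{-j-1}(k)=0$, the kernel vanishes too.
\end{proof}

\section{Applications}
In this section $G$ is not of symplectic type, and $d=d(G)$. Set $I_0=S\smallsetminus\{0\}$ and $\Gr=\Fl_{I_0}$. Since $L_{I_0}=G$, Proposition~\ref{prop:loops} gives $\Gr\simeq\LG/G\cong\LG_*\simeq\Omega^{1,1}G$. Consequently,
\begin{equation}\label{eq:shift}
\bpi_i(BG)_{-1}\cong\bpi_{i-1}(\Gr)\qquad(i\geq2).
\end{equation}

\subsubsection*{A motivic Bott--Samelson theorem}
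If $d\ge3$, consider the following chain $J=(j_1,\dots,j_d)$ in the extended Dynkin diagram, in Bourbaki's numbering.
\[
\begin{array}{c|c|c|c|c}
B_r,\ D_r&F_4&E_6&E_7&E_8\\ \hline
(0,2,1)&(0,1,2)&(0,2,4,3)&(0,1,3,4,5)&(0,8,7,6,5,4,3)
\end{array}
\]
This subdiagram has type $A_d$ and $0$ is an end node, so $L_J/(L_J\cap P_{I_0})\cong\PP^d$. The nodes $j_1,\dots,j_{d-2}$ have no neighbors outside $J$. Every reduced word for a non-trivial element of $W^{I_0}$ ends in $s_0$. It follows inductively that $s_{j_m}\cdots s_{j_1}$ is the only element of $W^{I_0}$ of length $m$, for $m<d$. Thus every element of $W^{I_0}\smallsetminus W_J$ has length at least $d$.

\begin{proposition}\label{prop:vanishing}
The sheaves $\bpi_i(\Gr)$ vanish for $2\le i<d$.
\end{proposition}

\begin{proof}
We may assume $d\ge3$. By Lemma~\ref{lem:levi}, Corollary~\ref{cor:truncated} applies to $\PP^d\to\Gr$ with $m=d$. Let $\rho:\Gr\to\tau_{\le d-1}\Gr$ be the truncation. The tautological map $\gamma:\PP^d\to B\Gm$ has fiber $\A^{d+1}\smallsetminus0$, so it identifies $B\Gm$ with $\tau_{\le d-1}\PP^d$. Hence $\rho|_{\PP^d}\simeq\sigma\gamma$ for some map $\sigma:B\Gm\to\tau_{\le d-1}\Gr$.

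Since $B\Gm$ is $1$-truncated and $d\geq3$, Corollary~\ref{cor:truncated} extends $\gamma$ to a map $\tilde\gamma:\Gr\to B\Gm$. The maps $\rho$ and $\sigma\tilde\gamma$ agree on $\PP^d$, so they are homotopic by the same corollary. Thus $\rho$ factors through a $1$-truncated space. As $\rho$ is an isomorphism on $\bpi_i$ for $i<d$, the result follows.
\end{proof}

The space $K(\Z(2),4)$ is $1$-connected with $\bpi_2\cong\K_2^M$. Its higher homotopy sheaves are birational, because $\Omega^{1,1}K(\Z(2),4)\simeq K(\Z(1),3)\simeq K(\Gm,2)$. The space $BG$ is also $1$-connected, and $\bpi_2(BG)\cong\K_2^M$ by the motivic Matsumoto theorem of Morel and Sawant \cite{MS23}. Lemma~\ref{lem:positive} shows that a pointed map $BG\to K(\K^M_2,2)$ lifts uniquely through the Postnikov tower of $K(\Z(2),4)$. Therefore
\[
H^{4,2}(BG,\Z)\cong\Hom(\K_2^M,\K_2^M)\cong\Z,
\]
and a generator $c$ induces an isomorphism on $\bpi_2$.

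\begin{theorem}\label{thm:connectivity}
The map $c:BG\to K(\Z(2),4)$ has $d$-connected fibers.
\end{theorem}

\begin{proof}
The fiber is $1$-connected by the preceding discussion. Contracting the long exact homotopy sequence and using \eqref{eq:shift}, we find
\begin{equation}\label{eq:fiber}
\bpi_2(\fib(c))_{-1}=0,\qquad\bpi_i(\fib(c))_{-1}\cong\bpi_{i-1}(\Gr)\quad(i\ge3).
\end{equation}
By Proposition~\ref{prop:vanishing}, these sheaves vanish for $i\le d$. Lemmas~\ref{lem:positive} and~\ref{lem:detect}(1) now show, by induction on $i$, that $\bpi_i(\fib(c))=0$ for $i\le d$.
\end{proof}

\subsubsection*{The next homotopy sheaf in types $E_7$ and $E_8$}
\begin{theorem}\label{thm:next}
If $G$ has type $E_7$ or $E_8$, then $\bpi_{d+1}(\fib(c))\cong\K^{MW}_{d+1}$. In particular, Theorem~\ref{thm:connectivity} is sharp in these types.
\end{theorem}

\begin{proof}
By \eqref{eq:fiber} and Lemma~\ref{lem:detect}(2), it suffices to prove that $\bpi_d(\Gr)\cong\K_d^{MW}$.

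Let $J_1=J\cup\{2\}$, which has type $D_{d+1}$. Let $J_2=J\cup\{f\}$, where $f=6$ in type $E_7$ and $f=1$ in type $E_8$; this has type $A_{d+1}$. Write $v=s_{j_{d-1}}\cdots s_{j_1}$. The elements of $W^{I_0}$ of lengths $d$ and $d+1$ are
\[
s_2v,\quad s_{j_d}v,\quad s_2s_{j_d}v,\quad s_fs_{j_d}v.
\]
All of them lie in the closed set $\Theta=W_{J_1}\cup W_{J_2}$. By Corollary~\ref{cor:truncated}, the connected spaces $\Gr$ and $\Fl_{I_0}^\Theta$ have the same $d$-truncation. Equation \eqref{eq:opens} shows that the subsheaves indexed by $W_{J_1}$ and $W_{J_2}$ intersect in the one indexed by $W_J$. Lemma~\ref{lem:levi} then gives
\[
\Fl_{I_0}^\Theta\simeq Q\sqcup_{\PP^d}\PP^{d+1},
\]
where $Q$ is the split quadric of dimension $2d$ and both embeddings of $\PP^d$ are linear.

Choose coordinates so that the punctured cone over $Q$ is
\[
\tilde Q=\{(x,y)\in\A^{d+1}\times\A^{d+1}:x\cdot y=0\}\smallsetminus0
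\]
and $\PP^d$ is given by $y=0$. Passing to a $\Gm$-torsor does not change $\bpi_d$, so we may replace the pushout by
\[
\tilde Q\sqcup_{\A^{d+1}\smallsetminus0}(\A^{d+2}\smallsetminus0).
\]
Since $\A^{d+2}\smallsetminus0$ is $d$-connected, collapsing it does not change the $d$-truncation. We are left with the cofiber of $\{y=0\}\subset\tilde Q$.

The open sets $\{x\neq0\}$ and $\{y\neq0\}$ cover $\tilde Q$, and each is a vector bundle over $\A^{d+1}\smallsetminus0$. Write $E$ for their intersection. By Zariski descent, our cofiber is the cofiber of $y:E\to\A^{d+1}\smallsetminus0$. Up to affine space bundles, this map is $SL_{d+1}/SL_{d-1}\to SL_{d+1}/SL_d$, so its motivic fiber is $\A^d\smallsetminus0$. This fiber is $(d-2)$-connected and the base is $(d-1)$-connected. By homotopy excision \cite[Proposition 3.5]{ABH25}, the map $\Sigma(\A^d\smallsetminus0)\to\cof(y)$ has $(2d-2)$-connected fibers. We conclude that $\bpi_d(\Gr)\cong\bpi_d(S^{2d,d})\cong\K_d^{MW}$.
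\end{proof}

\subsubsection*{Torsors and weight two motivic cohomology}
In the last two results, $k$ is again an arbitrary field.

\begin{cor}\label{cor:torsors}
If $X$ is a smooth affine $k$-scheme, then $c:H^1_{\mathrm{Nis}}(X,G)\to CH^2(X)$ is bijective for $\dim X\le d$ and surjective for $\dim X=d+1$.
\end{cor}

\begin{proof}
By affine representability, this is the map induced on $\pi_0$ by $\Map(X,BG)\to\Map(X,K(\Z(2),4))$. By Theorem~\ref{thm:connectivity}, each fiber of the latter map is the space of sections of a $d$-connected sheaf on the small Nisnevich site of $X$. This site has homotopy dimension at most $\dim X$. The fibers are therefore non-empty if $\dim X\le d+1$, and connected if $\dim X\le d$.
\end{proof}

\begin{cor}\label{cor:fields}
For $i<d$, the class $c$ induces isomorphisms $\pi_i\,G(k[\Delta^\bullet])\cong H^{3-i}(k,\Z(2))$. If $d\ge3$, then $\pi_2\,G(k[\Delta^\bullet])\cong K_3^{ind}(k)$.
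\end{cor}

\begin{proof}
By affine representability, the left side is $\bpi_{i+1}(BG)(k)$. Apply Theorem~\ref{thm:connectivity}, and recall that $H^1(k,\Z(2))\cong K_3^{ind}(k)$.
\end{proof}

\begin{rem}
The Beilinson--Soul\'e conjecture predicts that $H^p(k,\Z(2))=0$ for $p\le0$. By Corollary~\ref{cor:fields}, the cases $-3\le p\le0$ are equivalent to the vanishing of $\pi_3,\dots,\pi_6$ of the simplicial group $E_8(k[\Delta^\bullet])$. Our arguments do not prove this vanishing.
\end{rem}

\end{document}
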